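\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\wt}{\widetilde}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\bord}{\partial_\infty\wt M}
\newcommand{\Gr}{\mathscr G}
\newcommand{\D}{\mathscr D}
\newcommand{\N}{\mathscr N}
\newcommand{\nn}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\KK}{\mathbf K}

\title{Smooth equilibrium states and harmonic measures\\ in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $M$ be a closed locally symmetric manifold with negative curvature, not covered by the quaternionic or the octonionic hyperbolic plane. We determine all the smooth potentials on $T^1M$ whose Patterson measure class is the harmonic measure class of an elliptic diffusion on $M$. Up to coboundaries and constants, they are exactly the closed $1$-forms on $M$. The Patterson measure of any other smooth potential is singular to the harmonic measure of every diffusion and of every finitely supported random walk. In particular, the harmonic measure of an arbitrary Riemannian metric on $M$ is either in the Lebesgue class, or singular to the Patterson measures of all smooth potentials.\footnote{{\bf Keywords:} geodesic flow, equilibrium state, Patterson measure, harmonic measure, Na\"im kernel, cross-ratio, rigidity. {\bf AMS codes:} 37D35, 37D40, 31C35, 58J65, 60J50, 53C24}
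\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M=\Ga\bs\wt M$ be a closed connected locally symmetric manifold with negative curvature, of dimension $n\geq2$. There are two classical sources of $\Ga$-invariant measure classes on the boundary at infinity $\bord$, and the aim of this paper is to compare them.

The first source is dynamical. A {\it potential}, that is, a H\"older function $F:T^1M\to\RR$, has a unique equilibrium state for the geodesic flow, which is described by a Patterson measure $\mu^F$ on $\bord$. Paulin and Pollicott \cite{PP} computed the dimension of these measures, and proved Khintchine theorems and logarithm laws for them.

The second source is probabilistic. By a {\it diffusion} on $M$, we mean the process generated by an elliptic operator $L$ of order two, with smooth real coefficients, such that $L1=0$. An example is the Brownian motion of any Riemannian metric on $M$, whatever its curvature. By a {\it finite range walk}, we mean a random walk on $\Ga$ whose step distribution has finite support, generating $\Ga$ as a semigroup. In both cases, almost every path converges in $\wt M$ to a point at infinity, whose law is the {\it harmonic measure} $\nu$.

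By the Hamenst\"adt--Ledrappier correspondence \cite[Prop.~3.6]{PP}, the measure $\nu$ is equivalent to $\mu^F$ for some potential $F$. Which potentials occur in this way? If random walks with infinite support are allowed, they all do, by a theorem of Connell and Muchnik \cite{CM}. For local processes, rigidity is expected. The conjectures of Sullivan and Kaimanovich (see \cite{LS}) predict that the Brownian motion of a negatively curved metric gives the Liouville or the Bowen--Margulis measure of that metric only in the locally symmetric case. They were proved for surfaces by Katok \cite{Kat} and Ledrappier \cite{Led1}; see \cite{Fox} for a recent account. The singularity conjecture of Kaimanovich and Le Prince \cite{KL} predicts that a finite range walk never gives the Lebesgue class; see \cite{Ben,KT,Bog} for the recent progress on it. Each of these problems is about one prescribed potential.

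The main result of this paper answers the question on $M$ for all smooth (that is, ${\rm C}^\infty$) potentials and all diffusions at once. Let us say that $F$ is {\it trivial} if it is cohomologous to $v\mapsto c+\theta(v)$, where $c\in\RR$ and $\theta$ is a closed $1$-form on $M$.

\begin{theo}\label{theo:main}
Assume that $\wt M$ is neither the quaternionic nor the octonionic hyperbolic plane. For every smooth potential $F$, the following assertions are equivalent.
\begin{enumerate}
\item[(1)] There is a diffusion on $M$ whose harmonic measure is not singular to $\mu^F$.
\item[(2)] There is a diffusion on $M$ whose harmonic measure is equivalent to $\mu^F$.
\item[(3)] The potential $F$ is trivial.
\end{enumerate}
Furthermore, if $F$ is not trivial, then $\mu^F$ is singular to the harmonic measure of every finite range walk.
\end{theo}

Thus the measure classes which come both from a smooth potential and from a diffusion form a finite dimensional family, parametrised by $H^1(M;\RR)$. For Brownian motions, only one class remains.

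\begin{coro}\label{coro:brownian}
Let $M$ be as in Theorem \ref{theo:main}. The harmonic measure of any Riemannian metric on $M$ is either in the Lebesgue class of the sphere $\bord$, or singular to $\mu^F$ for every smooth potential $F$.
\end{coro}

For surfaces, by the conformal invariance of harmonic measure, this corollary is close to the weighted marked length spectrum rigidity of Gogolev and Rodriguez Hertz \cite{GRH}. Conformal invariance is lost when $n\geq 3$, and when there is a drift. In Section \ref{sec:appli}, we restate the corollary in terms of Green lengths, which govern the logarithm laws of harmonic measures.

The proof compares two estimates on $m\times m$ determinants of cross-ratios between two small sets at infinity, at distance $T$ from each other. In constant curvature, they read as follows. For a harmonic measure, these determinants decay exponentially in $T$, with rate at least about $m^{1+1/(n-1)}$ (Section \ref{sec:harmonic}). The reason is that a harmonic function is determined by its values on a hypersurface. For a nontrivial smooth potential, the rate is at most about $m^{1+1/(2n-2)}$ (Section \ref{sec:gibbs}). The reason is that the derivative of $\int F$ along the unstable leaves is algebraically independent of the stable variable, which doubles the number of variables.

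Cross-ratios and the Na\"im kernel are classical tools for comparing measure classes, see \cite{Led2,BHM}. The counting argument of Section \ref{sec:harmonic} is in the spirit of \cite{CoM,BH}. The idea of studying the polynomial relations satisfied along a stable leaf by unstable jets is used in the proof of Katok's entropy conjecture \cite{OAI}, though no result of that paper is needed here.

Theorem \ref{theo:main} does not prove the conjectures of Sullivan and Kaimanovich. The diffusion is arbitrary, but the geodesic flow carrying the potential is the locally symmetric one.

\section{A summary of the boundary theory of potentials and diffusions}\label{sec:summary}

We normalise the maximum of the sectional curvature to be $-1$. Let $G$ be the identity component of the isometry group of $\wt M$. Fix $o\in\wt M$ and a geodesic line through $o$, from $\xi_0$ to $\eta_0$. Let $A=(a_t)_{t\in\RR}$, with $a_t=\exp tX$, be the group of transvections along this line, with unit speed. Let $K_0$ be the pointwise stabiliser of the line in $G$. Then $T^1\wt M=G/K_0$, and the geodesic flow is the right translation by $a_t$.

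Let $N^-$ and $N^+$ be the horospherical subgroups fixing $\eta_0$ and $\xi_0$ respectively. The Lie algebra of $G$ is $\nn^-\oplus\RR X\oplus\kk_0\oplus\nn^+$. We identify $N^\pm$ with $\nn^\pm$ by the exponential map. For $y\in N^-$ and $x\in N^+$, we write
$$y_t=a_{-t}\,y\,a_t\quad\text{and}\quad x_t=a_t\,x\,a_{-t}\;.$$
We have $\nn^\pm=\nn^\pm_1\oplus\nn^\pm_2$, and these two maps multiply $\nn_i^\pm$ by $e^{-it}$. The space $\nn_1^\pm$ generates $\nn^\pm$ and is irreducible under $K_0$. Its dimension $d$ is $n-1$, $n-2$, $n-4$ or $n-8$ in the real, complex, quaternionic or octonionic case. The critical exponent of $\Ga$ is $\delta_\Ga=2n-2-d$. By inspection, the assumption of Theorem \ref{theo:main} is equivalent to
\begin{equation}\label{eq:numerical}
\max\{n,\delta_\Ga\}<2d+1\;.
\end{equation}
It is used only in Section \ref{sec:appli}.

\medskip
Let $F$ be a potential, with pressure $P(F)$. Its Patterson density (see \cite{PPS}) is the $\Ga$-equivariant family $(\mu^F_p)_{p\in\wt M}$ of finite measures on $\bord$ such that $\mu^F=\mu_o^F$ is a probability measure and
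\begin{equation}\label{eq:patterson}
\frac{d\mu^F_p}{d\mu^F_o}(\eta)=\lim_{q\to\eta}\;\exp\Big(\int_p^q(F-P(F))-\int_o^q(F-P(F))\Big)\;.
\end{equation}
The measure $\mu^F$ is ergodic under $\Ga$ and has no atom. Its class does not change when a constant or a coboundary is added to $F$. It is the Lebesgue class when $F=0$.

\medskip
We treat diffusions and finite range walks together. The state space $\Sigma$ is $\wt M$ for a diffusion, and the orbit $\Ga o$ for a walk. For a walk with step distribution $\lambda$, the generator is $Lu(\ga o)=\sum_s\lambda(s)\big(u(\ga so)-u(\ga o)\big)$, and integrals over $\Sigma$ are sums. A function $u$ on $\Sigma$ is {\it harmonic} if $Lu=0$. Let $\Gr$ be the Green function of $L$ on $\Sigma$. We will use the following classical facts, see \cite{Anc1,AS} for diffusions and \cite{Anc2,INO,Gou} for walks.

\begin{enumerate}
\item[(H1)] If $\epsilon>0$ is small, then $L+\epsilon$ has a Green function $\Gr_\epsilon\geq\Gr$, and $\Gr_\epsilon(p,o)\to0$ as $p\to\infty$. This is the spectral gap due to the nonamenability of $\Ga$. By the resolvent identity, $\int_\Sigma\Gr(p,q)\Gr(q,o)\,dq\leq\frac1\epsilon\,\Gr_\epsilon(p,o)$.
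\item[(H2)] The {\it Na\"im kernel} $\Theta(p,q)=\frac{\Gr(p,q)}{\Gr(p,o)\Gr(o,q)}$ extends to a positive continuous function on the set of pairs of distinct points of $(\Sigma-\{o\})\cup\bord$.
\item[(H3)] The harmonic measures $\nu_p$ seen from $p\in\Sigma$ satisfy $\frac{d\nu_p}{d\nu_o}(\eta)=k_\eta(p)$. The Martin kernel $k_\eta(p)=\lim_{q\to\eta}\frac{\Gr(p,q)}{\Gr(o,q)}$ is jointly continuous, harmonic in $p$ and H\"older in $\eta$. For $p\neq o$, it is equal to $\Theta(p,\eta)\,\Gr(p,o)$.
\end{enumerate}

Let $\mu$ be either $\mu^F$ or $\nu=\nu_o$. For every $\ga\in\Ga$, the function $\kappa_\ga=\frac{d\ga_*\mu}{d\mu}$ is positive and H\"older. If $\{\xi,\xi'\}\cap\{\eta,\eta'\}=\emptyset$, define the {\it cross-ratio} of $\mu$ by
$$B_\mu(\xi,\xi';\eta,\eta')=\lim_{\ga o\to\xi,\;\ga'o\to\xi'}\;\frac{\kappa_\ga(\eta)\,\kappa_{\ga'}(\eta')}{\kappa_\ga(\eta')\,\kappa_{\ga'}(\eta)}\;.$$
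For a harmonic measure, this is $\frac{\Theta(\xi,\eta)\Theta(\xi',\eta')}{\Theta(\xi,\eta')\Theta(\xi',\eta)}$. For a Patterson measure, Equation \eqref{eq:patterson} and the exponential convergence of asymptotic geodesics give
\begin{equation}\label{eq:crossF}
\log B_{\mu^F}(\xi,\xi';\eta,\eta')=\Big(\int_\xi^\eta+\int_{\xi'}^{\eta'}-\int_\xi^{\eta'}-\int_{\xi'}^\eta\Big)(F-P(F))\;.
\end{equation}
Here the four geodesic lines are truncated by horoballs centred at their endpoints, and these horoballs shrink to their centres.

\begin{lemm}\label{lem:cross}
If $\nu$ and $\mu^F$ are not mutually singular, then they are equivalent and $B_\nu=B_{\mu^F}$.
\end{lemm}

\begin{proof}
By \cite[Prop.~3.6]{PP}, the measure $\nu$ is equivalent to a Patterson measure. Hence both measures are ergodic, and so they are equivalent. By \cite[Th\'eo.~1.c]{Led2}, their cocycles are cohomologous: the two functions $\kappa_\ga(\eta)$ differ by a factor $e^{u(\ga^{-1}\eta)-u(\eta)}$, with $u$ continuous. The terms $u(\eta)$ and $u(\eta')$ cancel in the cross-ratio. When $\ga o$ tends to a point outside $\{\eta,\eta'\}$, the visual distance between $\ga^{-1}\eta$ and $\ga^{-1}\eta'$ tends to $0$. Hence the other terms disappear in the limit.
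\end{proof}

We fix closed Euclidean balls $U\subset N^-$ and $V\subset N^+$ centred at $0$, with $\nn_1^\pm$ orthogonal to $\nn_2^\pm$. They are taken small enough, depending only on $\wt M$. For $g\in G$ and $T\geq0$, define a kernel on $U\times V$ by
$$K^\mu_{g,T}(y,x)=B_\mu(gy\xi_0,\,g\xi_0\,;\;ga_Tx\eta_0,\,g\eta_0)\;.$$
The quantity studied in the next two sections is
$$\D_m(\mu,T)=\sup\big\{\,\big|\det\big(K^\mu_{g,T}(y^i,x^j)\big)_{1\leq i,j\leq m}\big|\;:\;g\in G,\;y^i\in U,\;x^j\in V\big\}\;.$$

\section{Cross-ratio determinants of harmonic measures}\label{sec:harmonic}

Let $\nu$ be the harmonic measure of a diffusion or of a finite range walk. This section is devoted to the following upper bound.

\begin{theo}\label{theo:upper}
For every $b>\max\{n,\delta_\Ga\}$, there exists $c>0$ such that, for every large enough $m$,
$$\limsup_{T\to+\infty}\;\frac1T\log\D_m(\nu,T)\leq-c\;m^{1+\frac1{b-1}}\;.$$
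\end{theo}

In the coordinates $(y,r)\mapsto y\,a_{\log r}\,o$, the metric of $\wt M$ is $r^{-2}(dr^2+q_1)+r^{-4}q_2$. Here $q_1,q_2$ are nonnegative left-invariant quadratic forms on $N^-$, whose sum is positive definite. The volume form is a multiple of $r^{-1-\delta_\Ga}\,dr\,dy$.

Let $\rho$ be the distance of the conformal metric $dr^2+q_1+r^{-2}q_2$. It is invariant under $N^-$, and $a_t$ multiplies it by $e^t$. It extends to a proper distance on $(\wt M\cup\bord)-\{\eta_0\}=N^-\times[0,+\infty[$, which induces the usual topology. Indeed, vertical segments have their Euclidean length, and the metric dominates $dr^2+q_1+q_2$ where $r\leq1$. In constant curvature, $\rho$ is the Euclidean distance of the upper halfspace.

We denote by $B(z,s)$ the closed balls for $\rho$, and we put $B(s)=B(\xi_0,s)$. We take $V$ so small that $V\eta_0$ is disjoint from $B(1)$.

The first step is an equicontinuity property, valid at all scales and up to the boundary.

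\begin{lemm}\label{lem:osc}
There exists $\vartheta\in\;]0,\frac12[$ with the following property. Let $g\in G$, let $B(z,s)$ be any ball, and let $u$ be a harmonic function on $\Sigma$ such that $|u|\leq k_{g\eta_0}$ on $\Sigma\cap gB(z,s)$. Then the oscillation of $u/k_{g\eta_0}$ on $\Sigma\cap gB(z,\vartheta s)$ is at most $\frac16$.
\end{lemm}

\begin{proof}
Let $k=k_{g\eta_0}$. Assume first that $z\in\bord$. We may multiply $g$ on the right by an element of $N^-A$, and then on the left by an element of $\Ga\cap G$. Hence we may assume that $z=\xi_0$, that $g$ lies in a fixed compact set, and that $s$ is a fixed number, so small that $gB(s)$ is far from $o$. The constants below are uniform in $g$ and $u$.

Let $\chi:\wt M\to[0,1]$ be equal to $1$ on $gB(s/2)$ and to $0$ outside $gB(3s/4)$, with bounded Riemannian derivatives of order at most $2$. Let $\varsigma=-L(\chi u)$. Since $u$ is harmonic and the jumps, if any, are bounded, $\varsigma$ vanishes outside $gB(c_2s)-gB(c_1s)$, for constants $0<c_1<\frac12<c_2$ depending only on $L$. By Harnack's inequality, the interior gradient estimate and (H2), we have $|\varsigma|\leq C\,\Gr(\cdot,o)$.

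By (H1), both $\chi u$ and $\int\Gr(\cdot,q)\varsigma(q)\,dq$ tend to $0$ at infinity. Their difference is harmonic, hence it vanishes. For $p\in\Sigma\cap gB(c_1s/2)$, we therefore have
$$\frac{u(p)}{k(p)}=\int_\Sigma\frac{\Theta(p,q)}{\Theta(p,g\eta_0)}\;\Gr(o,q)\,\varsigma(q)\,dq\;.$$
The measure $\Gr(o,q)|\varsigma(q)|\,dq$ has bounded mass, by (H1) and Harnack's inequality. The pairs $(p,q)$ and $(p,g\eta_0)$ stay in a compact set on which $\Theta$ is continuous and positive. By uniform continuity, the conclusion holds in this case with some constant $\vartheta_0<\frac12$.

Now let $z\in\wt M$. If $r(z)\leq\vartheta_0s/4$, let $z'$ be the boundary point below $z$. For $\vartheta\leq\vartheta_0/4$, we have $B(z,\vartheta s)\subset B(z',\vartheta_0s/2)$ and $B(z',s/2)\subset B(z,s)$. Hence the first case applies.

If $r(z)>\vartheta_0s/4$, let $\ell=\min\{1,s/r(z)\}$. Then $B(z,s)$ contains the Riemannian ball of centre $z$ and radius $\ell/3$. For $\vartheta$ small, $B(z,\vartheta s)$ is contained in the concentric one of radius $8\vartheta\ell/\vartheta_0$. For a walk, the image by $g$ of the latter ball contains at most one point of $\Sigma$ when $\vartheta$ is small. For a diffusion, since $\nabla\log k$ is bounded, $u/k$ solves a uniformly elliptic equation with bounded coefficients and no term of order $0$. The interior H\"older estimate then gives the result for $\vartheta$ small.
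\end{proof}

Let $g\in G$. Let $E$ be an $m$-dimensional real vector space of functions of the form $w=u/k_{g\eta_0}$, where $u$ is harmonic on $\Sigma$ and $w$ is bounded on $\Sigma\cap gB(1)$. Fix a Lebesgue measure on $E$. For $s\in\;]0,1]$, let
$$\|w\|_s=\sup_{\Sigma\,\cap\, gB(s)}|w|\quad\text{and}\quad v(s)=\operatorname{Leb}\{w\in E:\|w\|_s\leq1\}\in\;]0,+\infty]\;.$$

\begin{prop}\label{prop:volume}
Let $b>\max\{n,\delta_\Ga\}$. There exist $c>0$ and $m_0$, independent of $g$ and $E$, such that if $m\geq m_0$, then $v(1)\leq\exp\big(-c\,m^{1+\frac1{b-1}}\big)\;v(1/2)$.
\end{prop}

\begin{proof}
We transport $\rho$ and $r$ by $g$, and omit $g$ from the notation. Let $R$ be a positive even integer, and let $s_i=1-i/R$ for $0\leq i\leq R/2$. For a diffusion, let $S_i$ be the set of $p\in\wt M$ with $\rho(\xi_0,p)=s_i$. For a walk, let $S_i$ be the set of points of $\Sigma\cap B(s_i)$ from which the walk can leave $B(s_i)$ in one step.

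By (H1)--(H3), the function $k=k_{\eta_0}$ tends to $0$ at infinity in $B(1)$. So does $u=wk$, for every $w\in E$. The maximum principle, applied to $\pm u-(\sup_{S_i}|w|)\,k$, gives
\begin{equation}\label{eq:max}
\|w\|_{s_i}=\sup_{S_i}|w|\;.
\end{equation}

Let $\N$ be a maximal $(\vartheta/R)$-separated subset of $\Sigma\cap B(1)$ for $\rho$. For $i\geq1$, let $\N_i$ be the set of points of $\N$ at distance at most $\vartheta/R$ from $S_i$. We claim that
\begin{equation}\label{eq:count}
\sum_i\operatorname{Card}\N_i\leq C\,R^b\;.
\end{equation}
For $h\in[1/R,1]$, the part of $B(1)$ where $h\leq r\leq2h$ has a Riemannian $1$-neighbourhood of volume $O(h^{-\delta_\Ga})$. For a diffusion, this part hence contains $O(h^{-\delta_\Ga}(hR)^n)$ points of $\N$. Each of them lies in at most one $\N_i$, since $\vartheta<\frac12$. For a walk, it contains $O(h^{-\delta_\Ga})$ points of $\N$. Each of them lies in $O(hR)$ sets $\N_i$, since a step at that height has $\rho$-length $O(h)$.

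Consider now the points of $\N$ with $r\leq1/R$. The balls of radius $\vartheta/(3R)$ around them are disjoint, and each contains a Riemannian ball of fixed radius, at a height comparable to $1/R$. Hence there are $O(R^{\delta_\Ga})$ such points, and each lies in $O(1)$ sets $\N_i$. Summing over the dyadic values of $h$, we obtain the bound $O(R^{\max\{n,\delta_\Ga\}}\log R)$, which proves Equation \eqref{eq:count}.

Cut $[-1,1]$ into $12$ intervals of length $\frac16$. Partition the set $\{\|w\|_{s_{i-1}}\leq1\}$ according to the intervals containing the values of $w$ on $\N_i$. Let $w,w'$ belong to the same piece, and let $p\in S_i$. The ball $B(p,1/R)$ is contained in $B(s_{i-1})$, and $B(p,\vartheta/R)$ contains a point of $\N_i$. By Lemma \ref{lem:osc}, we have $|w(p)-w'(p)|\leq\frac36$. By Equation \eqref{eq:max}, each piece is therefore contained in a translate of $\{\|w\|_{s_i}\leq\frac12\}$. Thus
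$$v(s_{i-1})\leq12^{\operatorname{Card}\N_i}\;2^{-m}\;v(s_i)\;.$$
Multiplying these inequalities, we get $v(1)\leq12^{CR^b}\,2^{-mR/2}\,v(1/2)$. We conclude by taking for $R$ the largest even integer such that $CR^{b-1}\log12\leq\frac m4\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:upper}]
Fix $g$, $T$, $y^i$ and $x^j$ as in the definition of $\D_m(\nu,T)$, and let $g'=ga_T$. The function $k_{g'x^j\eta_0}/k_{g'\eta_0}$ extends continuously to the points at infinity of $g'B(1)$. Let $w_j$ be its multiple with value $1$ at $g'\xi_0$. Then
$$K^\nu_{g,T}(y^i,x^j)=w_j(gy^i\xi_0)\;.$$
By (H2), (H3) and cocompactness, we have $|w_j|\leq C$ on $g'B(1)$, with $C$ uniform. The points $gy^i\xi_0=g'a_{-T}\,y^i\xi_0$ lie in the interior of $g'B(2^{-l})$, for an integer $l\geq T-O(1)$.

We may assume that the $w_j$ are linearly independent. Let $E$ be their span, with the Lebesgue measure given by this basis, and define $v(s)$ using $g'$. The convex hull of the $\pm w_j/C$ shows that $v(1)\geq(2/C)^m/m!$. Evaluation at the points $gy^i\xi_0$ maps $\{\|w\|_{2^{-l}}\leq1\}$ into $[-1,1]^m$. Hence
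$$\big|\det\big(w_j(gy^i\xi_0)\big)\big|\leq \frac{2^m}{v(2^{-l})}\leq C^m\,m!\;\exp\big(-c\,l\,m^{1+\frac1{b-1}}\big)\;,$$
by Proposition \ref{prop:volume} applied to $g'a_{-i\log2}$ for $0\leq i<l$.
\end{proof}

\section{Cross-ratio determinants of smooth Gibbs states}\label{sec:gibbs}

Let $F$ be a smooth potential. We now prove a bound in the opposite direction.

\begin{theo}\label{theo:lower}
Assume that $F$ is not trivial. Let $N\geq1$ and $m=\binom{N+d}{d}^2$. Then
$$\liminf_{T\to+\infty}\;\frac1T\log\D_m(\mu^F,T)\geq-2Nm\;.$$
\end{theo}

We begin with two reductions. We may assume that $P(F)=0$, by adding a constant to $F$. We may assume that $\Ga\subset G$, since a potential which is trivial on a finite normal cover is trivial, by averaging.

We view $F$ as a $K_0$-invariant function on $\Ga\bs G$, and the elements of the Lie algebra as vector fields on $\Ga\bs G$. We endow $\Ga\bs G$ with its invariant probability measure, for which the action of $A$ is mixing by Moore's theorem. For $x\in N^+$ and $y\in N^-$, let
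$$H_g(x)=\int_{-\infty}^0\big(F(gxa_t)-F(ga_t)\big)\,dt\;,\qquad H'_g(y)=\int_0^{+\infty}\big(F(gya_t)-F(ga_t)\big)\,dt\;.$$
These functions are smooth in $x$ and $y$. They depend continuously on $g\in\Ga\bs G$ in the ${\rm C}^\infty$ topology. For $Y\in\nn^+_i$ and $Z\in\nn^-_i$, let
$$w_Y(g)=d_0H_g(Y)=\int_{-\infty}^0e^{it}\,YF(ga_t)\,dt\;,\qquad w'_Z(g)=-d_0H'_g(Z)=-\int_0^{+\infty}e^{-it}\,ZF(ga_t)\,dt\;,$$
where $i\in\{1,2\}$ is the weight. We have
\begin{equation}\label{eq:transport}
(X+i)\,w_Y=YF\quad\text{and}\quad(X-i)\,w'_Z=ZF\;.
\end{equation}
The first lemma says that these functions are rough unless $F$ is trivial.

\begin{lemm}\label{lem:rough}
Assume that the derivative $Zw_Y$ exists almost everywhere, for all $Y\in\nn_1^+$ and $Z\in\nn_1^-$. Then $F$ is trivial. The same holds with $Yw'_Z$ instead of $Zw_Y$.
\end{lemm}

\begin{proof}
Differentiate along $Z$ the identity $e^sw_Y(ga_s)=w_Y(g)+\int_0^se^t\,YF(ga_t)\,dt$. The measurable function $h=Zw_Y$ then satisfies
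$$h(ga_s)=h(g)+\int_0^sZYF(ga_t)\,dt\;.$$
We use the following case of \cite[Theo.~A]{Wil}. Let $f$ be a smooth, volume preserving, accessible, partially hyperbolic diffeomorphism of a closed manifold, which is isometric along its centre bundle. If $h$ is measurable and $h\circ f-h$ is smooth, then $h$ coincides almost everywhere with a smooth function. This applies to the right translation by $a_1$, which is accessible since $N^-$ and $N^+$ generate $G$.

Hence $ZYF=Xh$ with $h$ smooth. As $[Y,Z]\in\RR X\oplus\kk_0$, the function $YZF-ZYF$ is a constant multiple of $XF$. So we also have $YZF=Xh'$ with $h'$ smooth. The assumption on $Yw'_Z$ leads to the same two equations. By mixing, we have in the sense of distributions
$$Zw_Y=\lim_{s\to+\infty}\int_{-s}^0ZYF(\,\cdot\,a_t)\,dt=h-\int h\;,\quad\text{and similarly}\quad Yw'_Z=h'-\int h'\;.$$
Since $\nn_1^-$ generates $\nn^-$, the derivative of $w_Y$ along any element of $\nn^-$ is smooth. By its definition, $w_Y$ has continuous derivatives of all orders along any element of $\RR X$, $\kk_0$ or $\nn^+$. Thus the Lie algebra has a basis $(E_j)$ such that $\sum_jE_j^{2l}\,w_Y$ is continuous for every $l$. By elliptic regularity, $w_Y$ is smooth for $Y\in\nn_1^+$.

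The cocycle relation $H_g(xx')=H_g(x)+H_{gx}(x')$ gives $w_{[Y_1,Y_2]}=Y_1w_{Y_2}-Y_2w_{Y_1}$. Hence $w_Y$ is smooth for every $Y\in\nn^+$. The same argument applies to $w'_Z$.

Define a smooth $1$-form $\omega$ on $\Ga\bs G$ by $\omega(X)=F$, $\omega(\kk_0)=0$, $\omega(Y)=w_Y$ and $\omega(Z)=w'_Z$. It is $K_0$-invariant, so it descends to $T^1M$. We have $[X,Y]=-iY$ on $\nn_i^+$ and $[X,Z]=iZ$ on $\nn_i^-$. Equation \eqref{eq:transport} therefore says that $d\omega(X,\cdot)=0$, so that $d\omega$ is invariant under the geodesic flow.

By \cite[Theo.~3.1]{FH}, an exact smooth $2$-form on $T^1M$ which is invariant under the geodesic flow is a constant multiple of $d\omega_0$, where $\omega_0$ is the Liouville form. By the Gysin sequence, the projection $\pi:T^1M\to M$ induces an isomorphism on $H^1(\,\cdot\,;\RR)$. Hence $\omega=c\,\omega_0+\pi^*\theta+du$, with $\theta$ closed and $u$ smooth. Evaluating on $X$ shows that $F$ is trivial.
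\end{proof}

We now upgrade roughness to algebraic independence. Fix an integer $k>2Nm$. Let $J$ be the space of polynomials on $N^+$, of degree at most $k$ and without constant term. Let $j(g)\in J$ be the Taylor polynomial of $H_g$ at $0$. The group $AK_0$ acts linearly on $J$ by conjugation of the variable, and the action of $A$ is diagonalisable over $\RR$. The subspace $J_1$ of linear forms vanishing on $\nn_2^+$ is a full eigenspace of $A$, and is irreducible under $K_0$. We define $J'$, $j'(g)$ and $J'_1$ in the same way from $N^-$ and $H'_g$.

A {\it relation at $g$} is a smooth function $Q(y,f)$, defined for $y$ in a neighbourhood of $0$ in $N^-$ and $f\in J$, which is polynomial of degree at most $2k$ in $f$, and satisfies $Q(y,j(gy))=0$ for every $y$.

\begin{prop}\label{prop:relations}
Assume that $F$ is not trivial. For almost every $g$, there exists a smooth map $\sigma$, from a neighbourhood of $0$ in $N^-$ to $J$, such that every relation $Q$ at $g$ satisfies
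$$Q(y,\sigma(y)+p)=0\quad\text{for all $p\in J_1$ and all $y$ close to $0$.}$$
The same holds with $N^+,J',j',J_1'$ instead of $N^-,J,j,J_1$.
\end{prop}

\begin{proof}
Let $I_g$ be the vector space of the polynomials $f\mapsto Q(0,j(g)+f)$, where $Q$ is a relation at $g$. These polynomials vanish at $0$. For a given ball as domain, the pairs $(g,Q)$ such that $Q$ is a relation at $g$ form a closed subset of a Polish space. Hence $\bigcup_g\{g\}\times I_g$ is an analytic set, and $g\mapsto I_g$ is a Lebesgue measurable map to a finite union of Grassmannians.

We have $H_{ga_t}(x)=H_g(x_t)+\int_0^t\big(F(gx_ta_s)-F(ga_s)\big)\,ds$, and $H_{gz}(x)=H_g(zxz^{-1})$ for $z\in K_0$. Hence, for every $z\in AK_0$, the map $g\mapsto j(gz)-z^{-1}\cdot j(g)$ is smooth. Since $z$ normalises $N^-$, the relations at $g$ and at $gz$ correspond by a change of variables, and $I_{gz}=z^{-1}\cdot I_g$.

The law of $I_g$ is thus an $A$-invariant probability measure on the Grassmannians. Every $A$-orbit there converges to a fixed point, so that this law is carried by the fixed points. By ergodicity, $I_g$ is almost everywhere equal to a constant space $I$, which is invariant under $AK_0$.

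Let $W$ be the set of $f\in J$ such that $I$ is invariant under the translation by $f$. It is an algebraic subgroup of $J$, hence a vector subspace, and it is invariant under $AK_0$. The elements of $I$ vanish at $0$, hence on $W$.

By Fubini's theorem, for almost every $g$, we have $I_g=I$, and $I_{gy}=I$ for almost every $y\in N^-$. Fix such a $g$, and let $Q$ be a relation at $g$. Then $(y',f)\mapsto Q(yy',f)$ is a relation at $gy$. Therefore
\begin{equation}\label{eq:inI}
Q(y,j(gy)+\,\cdot\,)\in I
\end{equation}
for almost every $y$ in the domain of $Q$, and by continuity for every such $y$. In particular, $Q(y,\cdot)$ vanishes on $j(gy)+W$.

Choose relations $Q_1,\dots,Q_s$ at $g$ such that the $Q_i(0,j(g)+\,\cdot\,)$ form a basis of $I$. For $y$ close to $0$, the polynomials $Q_i(y,\cdot)$ remain linearly independent. By Equation \eqref{eq:inI}, they span the translate $\{\phi(\,\cdot\,-j(gy)):\phi\in I\}$ of $I$, which therefore depends smoothly on $y$. The orbit map from $J/W$ to the Grassmannian is an immersion, and $y\mapsto j(gy)$ is continuous. Hence $y\mapsto j(gy)\bmod W$ is smooth near $0$. Let $\sigma$ be a smooth lift of this map to $J$.

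It remains to prove that $J_1\subset W$. Otherwise $J_1\cap W=\{0\}$ by irreducibility, and $W$ is contained in the sum of the other eigenspaces of $A$. The component of $j(gy)$ in $J_1$ is then smooth in $y$ near $0$, for almost every $g$. This component is $Y\mapsto w_Y(gy)$ on $\nn_1^+$, so that $F$ is trivial by Lemma \ref{lem:rough}, a contradiction. The last assertion is proved symmetrically.
\end{proof}

Let us now express the kernel $K_{g,T}=K^{\mu^F}_{g,T}$ in terms of these jets. For $y\in U$ and $x\in V$, define $y^{-1}\!*x\in N^+$ and $x^{-1}\!*y\in N^-$ by
$$(y^{-1}\!*x)\,\eta_0=y^{-1}x\,\eta_0\quad\text{and}\quad(x^{-1}\!*y)\,\xi_0=x^{-1}y\,\xi_0\;.$$
The map $(y,x)\mapsto y^{-1}\!*x$ is smooth. It vanishes when $x=0$, and is equal to $x$ when $y=0$. The symmetric statements hold for $x^{-1}\!*y$.

\begin{lemm}\label{lem:formula}
There exist smooth functions $\chi_0,\chi,\chi_1$ on $\Ga\bs G\times U\times V$, vanishing when $y=0$ and when $x=0$, such that, with $g'=ga_T$,
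$$\log K_{g,T}(y,x)=H_{gy}(y^{-1}\!*x_T)-H_g(x_T)+H'_{g'x}(x^{-1}\!*y_T)-H'_{g'}(y_T)+\varphi_{g,T}(y,x)\;,$$
where
$$\varphi_{g,T}(y,x)=\chi_0(g;y,x_T)+\int_0^T\chi(ga_t;y_t,x_{T-t})\,dt+\chi_1(g';y_T,x)\;.$$
\end{lemm}

\begin{proof}
Let $\tau=\log r$, so that $\tau(a_tp)=\tau(p)+t$. For $(y,x)\in U\times V$, the geodesic line from $y\xi_0$ to $x\eta_0$ crosses $\{\tau=0\}$ transversally near $o$. Its unit tangent vector $v(y,x)$ at that point depends smoothly on $(y,x)$. For $0\leq t\leq T$, the line from $y\xi_0$ to $a_Tx\eta_0$ then crosses $\{\tau=t\}$ with tangent vector $a_t\,v(y_t,x_{T-t})$.

We cut the four lines of Equation \eqref{eq:crossF} at the images by $g$ of the crossings at $t=0$ and $t=T$. The middle part of the line indexed by $(y,x)$ contributes
$$\int_0^T\frac{F(ga_t\,v(y_t,x_{T-t}))}{d\tau(v(y_t,x_{T-t}))}\,dt\;.$$
The alternating sum of the four integrands defines $\chi$.

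The two lines coming from $gy\xi_0$ are the orbits of $gy\,(y^{-1}\!*x_T)$ and $gy$, and these two vectors are based on the same horosphere. Up to this horosphere, the difference of the two integrals is $H_{gy}(y^{-1}\!*x_T)$. From this horosphere to the crossings at $t=0$, it is a smooth function of $(g,y,x_T)$ which vanishes when $x=0$. The two lines coming from $g\xi_0$ give the same terms for $y=0$, with the opposite sign. This accounts for the first two terms and for $\chi_0$. The forward ends are treated symmetrically.
\end{proof}

The terms $H_g(x_T)$ and $H'_{g'}(y_T)$ are bounded and depend on one variable only. Removing them changes the $m\times m$ determinants by factors which are bounded above and below. From now on, $K_{g,T}$ denotes the kernel without these two terms.

We now consider the jets as free variables. Define a function on $(U\times J)\times(V\times J')$ by
$$\KK_{g,T}(y,f;x,f')=\exp\big(f(y^{-1}\!*x_T)+f'(x^{-1}\!*y_T)+\varphi_{g,T}(y,x)\big)\;.$$
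By Taylor's formula, we have, uniformly,
\begin{equation}\label{eq:jets}
K_{g,T}(y,x)=\KK_{g,T}\big(y,j(gy);x,j'(ga_Tx)\big)+O(e^{-kT})\;.
\end{equation}
In the next lemma and its proof, $O(\cdot)$ refers to every ${\rm C}^l$ norm on every compact set, uniformly in $g$ and $T$.

\begin{lemm}\label{lem:split}
There exist smooth functions $Q_1^g,\dots,Q_D^g$ on $U\times J$ and $R_1^g,\dots,R_D^g$ on $V\times J'$, polynomial of degree at most $2k$ in their second variable, and depending continuously on $g\in\Ga\bs G$ in the ${\rm C}^\infty$ topology, such that $\KK_{g,T}$ is, up to $O(e^{-kT})$, a linear combination of the products $Q_i^g\otimes R_l^{ga_T}$.
\end{lemm}

\begin{proof}
We first prove the statement for $\log\KK_{g,T}$, with degree $1$ instead of $2k$. For the terms $f(y^{-1}\!*x_T)$ and $\chi_0(g;y,x_T)$, it follows from Taylor's formula at order $k$ in the variable $x_T$. The two terms involving $y_T$ are similar. By symmetry, it remains to consider $\int_0^{T/2}\chi(ga_t;y_t,x_{T-t})\,dt$.

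Expand $\chi$ at order $2k$ in its last variable. Up to $O(e^{-kT})$, we obtain a sum of terms
$$x^\alpha\;e^{-wT}\int_0^{T/2}e^{wt}\,\chi_\alpha(ga_t;y_t)\,dt\;,$$
where $\chi_\alpha$ is smooth and $w\in[0,4k]$ is defined by $(x_t)^\alpha=e^{-wt}x^\alpha$. Write $\chi_\alpha$ as its Taylor polynomial of degree $6k$ in $y$, plus a remainder $\wt\chi_\alpha$. The polynomial contributes a polynomial in $y$ of degree at most $6k$. For the remainder, the integrand is $O(e^{-2kt})$. Up to $O(e^{-kT})$, its integral is hence equal to $\int_0^{+\infty}e^{wt}\,\wt\chi_\alpha(ga_t;y_t)\,dt$. This is a smooth function of $y$, continuous in $g$ and independent of $T$, as required.

Since $\chi_0,\chi,\chi_1$ vanish when $x=0$ and when $y=0$, we have $\log\KK_{g,T}=O((1+T)e^{-T})=O(e^{-T/2})$. We conclude by expanding the exponential at order $2k$, and by taking all the products of at most $2k$ of the functions found above.
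\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:lower}]
Identify $\nn_1^-$ and $\nn_1^+$ with $\RR^d$, and use the dual coordinates on $J_1'$ and $J_1$. Let $\sigma:\nn_1^-\to J$ be a polynomial map of degree at most $N$. For $\alpha,\beta\in\NN^d$ with $|\alpha|,|\beta|\leq N$, and for $Q$ a smooth function on $U\times J$, let
$$\Lambda_{\alpha\beta}(Q)=\text{the Taylor coefficient of $y^\alpha p^\beta$ in }Q(y,\sigma(y)+p)\;,\qquad y\in\nn_1^-,\;p\in J_1\;.$$
There are $m$ such linear forms.

Let $g$ be as in Proposition \ref{prop:relations}, and take for $\sigma$ the Taylor polynomial on $\nn_1^-$ of the map given there. A linear combination of the $Q_i^g$ which vanishes at all the points $(y,j(gy))$, with $y\in U$, is a relation at $g$. It is therefore annihilated by every $\Lambda_{\alpha\beta}$. By linear algebra, there exist signed measures $\lambda_{\alpha\beta}$ on $U$, each supported on at most $D$ points, such that
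\begin{equation}\label{eq:realise}
\Lambda_{\alpha\beta}(Q_i^g)=\int_UQ_i^g(y,j(gy))\,d\lambda_{\alpha\beta}(y)\qquad\text{for }1\leq i\leq D\;.
\end{equation}

Let $\Omega_C$ be the set of $g\in\Ga\bs G$ for which Equation \eqref{eq:realise} holds for some $\sigma$ with coefficients bounded by $C$, and some such measures with total variation at most $C$. By compactness, $\Omega_C$ is closed, and we have just seen that $\bigcup_C\Omega_C$ has full measure. We define in the same way $\sigma'$, $\Lambda'_{\beta'\alpha'}$, $\lambda'_{\beta'\alpha'}$ and $\Omega'_C$, using the functions $R_i^g$ and the coefficients of $x^{\beta'}q^{\alpha'}$, where $x\in\nn_1^+$ and $q\in J_1'$.

Fix $C$ such that $\Omega_C$ and $\Omega_C'$ both have measure greater than $\frac12$. Then, for every $T$, there exists $g\in\Omega_C$ such that $ga_T\in\Omega'_C$. Using the data at $g$ and the primed data at $ga_T$, consider the two $m\times m$ matrices
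$$\mathscr A=\big((\Lambda_{\alpha\beta}\otimes\Lambda'_{\beta'\alpha'})(\KK_{g,T})\big)\quad\text{and}\quad\mathscr B=\Big(\iint K_{g,T}\;d\lambda_{\alpha\beta}\,d\lambda'_{\beta'\alpha'}\Big)\;.$$
Their entries are bounded uniformly in $T$. By Lemma \ref{lem:split} and Equations \eqref{eq:jets} and \eqref{eq:realise}, we have $\mathscr B=\mathscr A+O(e^{-kT})$.

Let us compute $\det\mathscr A$. Let $\hat x$ and $\hat y$ be the components of $y^{-1}\!*x_T$ in $\nn_1^+$ and of $x^{-1}\!*y_T$ in $\nn_1^-$. The entry of $\mathscr A$ in row $(\alpha,\beta)$ and column $(\alpha',\beta')$ is the Taylor coefficient of $y^\alpha x^{\beta'}$ in
$$\frac{\hat x^\beta\,\hat y^{\alpha'}}{\beta!\,\alpha'!}\;\KK_{g,T}(y,\sigma(y);x,\sigma'(x))\;.$$
The last factor is equal to $1$ at $(0,0)$. Both $\hat x-e^{-T}x$ and $\hat y-e^{-T}y$ vanish when $x=0$ and when $y=0$. Hence this entry is zero unless $|\alpha|\geq|\alpha'|$ and $|\beta'|\geq|\beta|$. When both are equalities, the entry is $e^{-(|\alpha|+|\beta|)T}/(\alpha!\,\beta!)$ if $(\alpha,\beta)=(\alpha',\beta')$, and is zero otherwise.

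Order the indices $(\alpha,\beta)$ according to $|\alpha|-|\beta|$. The matrix $\mathscr A$ is then triangular, and
$$\det\mathscr A=\prod_{\alpha,\beta}\frac{e^{-(|\alpha|+|\beta|)T}}{\alpha!\,\beta!}\geq c_N\,e^{-2NmT}\;,$$
with $c_N>0$. Since $k>2Nm$, we have $\det\mathscr B\geq\frac{c_N}2\,e^{-2NmT}$ for $T$ large. By multilinearity, $\det\mathscr B$ is the integral of $\det(K_{g,T}(y^i,x^j))$ against a signed measure on $U^m\times V^m$, whose total variation is at most $C^{2m}$. The result follows.
\end{proof}

\section{Applications to harmonic measures}\label{sec:appli}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\nu$ be the harmonic measure of a diffusion or of a finite range walk. Assume that $\nu$ is not singular to $\mu^F$, and that $F$ is not trivial. By Lemma \ref{lem:cross}, we have $\D_m(\nu,T)=\D_m(\mu^F,T)$ for all $m$ and $T$. By Equation \eqref{eq:numerical}, we may choose $b$ such that $\max\{n,\delta_\Ga\}<b<2d+1$. Theorems \ref{theo:upper} and \ref{theo:lower} then give
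$$c\,\binom{N+d}{d}^{\frac2{b-1}}\leq2N$$
for every large $N$. This is impossible, since $2d>b-1$. We have proved that (1) implies (3), as well as the last claim. Clearly (2) implies (1).

Let us prove that (3) implies (2). We may assume that $F(v)=\theta(v)$. Let $\delta=P(F)$, and let $\phi$ be the primitive of $\theta$ on $\wt M$ vanishing at $o$. Let $\beta_\eta$ be the Busemann function of $\eta$ vanishing at $o$. By Equation \eqref{eq:patterson}, we have $d\mu_p^F(\eta)=e^{-\phi(p)-\delta\beta_\eta(p)}\,d\mu^F(\eta)$. The functions $e^{-\delta\beta_\eta}$ are eigenfunctions of the Laplacian $\Delta$ of $\wt M$, with eigenvalue $\delta(\delta-\delta_\Ga)$. So is
$$\psi(p)=\int e^{-\delta\beta_\eta(p)}\,d\mu^F(\eta)=e^{\phi(p)}\,\|\mu_p^F\|\;.$$
The form $d\log\psi$ is $\Ga$-invariant. Hence $L=\Delta+2\,\nabla\log\psi\cdot\nabla$ defines a diffusion on $M$, for which the functions $e^{-\delta\beta_\eta}/\psi$ are harmonic.

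For every continuous function $f$ on $\bord$, the function $p\mapsto\frac1{\|\mu_p^F\|}\int f\,d\mu_p^F$ is therefore harmonic. It tends to $f(\eta)$ as $p\to\eta$, because the family is equivariant, $\Ga$ is cocompact and $\mu^F$ has no atom. It thus solves the Dirichlet problem at infinity, and $\mu^F$ is the harmonic measure of $L$.
\end{proof}

Let us now fix any Riemannian metric on $M$, and consider its Brownian motion. The {\it Green length} of $\ga\in\Ga-\{1\}$ is
$$\ell_\Gr(\ga)=-\lim_{i\to+\infty}\frac1i\log\Gr(o,\ga^io)=-\log k_{\ga^+}(\ga^{-1}o)\;,$$
where $\ga^+$ is the attractive fixed point of $\ga$. Since $\Gr$ is symmetric, we have $\ell_\Gr(\ga^{-1})=\ell_\Gr(\ga)$. By \cite[Prop.~3.6]{PP}, a potential $F$ with zero pressure has $\mu^F$ equivalent to $\nu$ if and only if its periods are $-\ell_\Gr(\ga)$, and such a potential exists.

\begin{proof}[Proof of Corollary \ref{coro:brownian}]
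Assume that $\nu$ is not singular to $\mu^F$, with $F$ smooth and $P(F)=0$. The two measures are then equivalent. By Theorem \ref{theo:main}, the potential $F$ is cohomologous to $c+\theta$. Its periods are invariant under $\ga\mapsto\ga^{-1}$, so that $\theta$ is exact. Hence $\mu^F$ is in the Lebesgue class.
\end{proof}

Let $\ell(\ga)$ be the length of the closed geodesic of the locally symmetric metric associated to $\ga$. For the equilibrium state corresponding to $\nu$, the constant in the logarithm law \cite[Coro.~1.3]{PP} for the spiraling around this closed geodesic is $\ell(\ga)/\ell_\Gr(\ga)$. The last result says that the inverses of these constants are the averages of a smooth function only when they are all equal.

\begin{coro}
Let $M$ be as in Theorem \ref{theo:main}. If the Green lengths of a Riemannian metric on $M$ are the periods of a smooth function on $T^1M$, then $\ell_\Gr(\ga)=\delta_\Ga\,\ell(\ga)$ for every $\ga$.
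\end{coro}

\begin{proof}
Let $-F$ be such a function. By Liv\v sic's theorem, $F$ is cohomologous to the potential with zero pressure associated to $\nu$. Hence $P(F)=0$, and $\mu^F$ is equivalent to $\nu$. By the previous proof, $F$ is cohomologous to a constant, which is $-\delta_\Ga$ since $P(F)=0$.
\end{proof}

\noindent{\bf Remark.} Theorems \ref{theo:upper} and \ref{theo:lower} hold for the two excluded planes as well. There the pair $(\delta_\Ga-1,2d)$ is $(9,8)$ or $(21,16)$, so that the two estimates are compatible. These two cases are left open.

\end{document}
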